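\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\is}{\simeq}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\mO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
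\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathscr D}
\newcommand{\bfI}{\mathbf I}
\newcommand{\bfP}{\mathbf P}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Av}{\on{Av}}

\begin{document}
\title{Derived Satake equivalence for twisted loop symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a derived geometric Satake equivalence for the twisted loop symmetric space of any complex reductive group with a pinned involution. The equivariant derived category is the category of perfect complexes on the cotangent bundle of the dual symmetric variety. With loop rotation, it is the category of asymptotic Harish-Chandra modules for all pure inner forms of a dual real group. This proves two conjectures of T.-H.~Chen. As an application, we show that the stalks of $\IC$-complexes along certain minimal orbits are given by Kostant--Rallis polynomials.
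\end{abstract}
\maketitle

\section{Introduction}

Derived Satake equivalences for real groups and symmetric varieties have been found one family at a time: the quaternionic groups in \cite{CMNO}, the Lorentzian and octonionic groups in \cite{CO}, and the unitary groups in \cite{CDMN}. Two motivations for this work are relative Langlands duality \cite{BZSV} and the geometric Langlands program for real groups \cite{BZN}. In \cite{C2}, Chen proposed a uniform statement for \emph{twisted} loop spaces, in which all real forms in a pure inner class appear together on the spectral side. We prove it for every reductive group.

Let $G$ be a connected complex reductive group and let $\theta_0$ be an involution, possibly trivial, preserving a pinning. Put $F=\bC((t))$, $\mO=\bC[[t]]$ and $\theta(\gamma)(t)=\theta_0(\gamma(-t))$ for $\gamma\in G(F)$. The twisted loop symmetric space, denoted $L^\theta X$ in \cite{C2}, is
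\[\cX=\{\gamma\in G(F)\mid \gamma\theta(\gamma)=1\},\qquad g\cdot\gamma=g\gamma\theta(g)^{-1}.\]
The dual group $G^\vee$ carries a quasi-split involution $\theta^\vee$ dual to $\theta_0$. The dual symmetric variety is a finite union of orbits
\[X^\vee=\{g\in G^\vee\mid g\theta^\vee(g)=1\}=\bigsqcup_{i\in\cI}G^\vee/K_i^\vee,\]
one for each pure inner form of the quasi-split real form of $G^\vee$. Let $\fg^\vee=\fk_i^\vee\oplus\fp_i^\vee$ be the Cartan decompositions. Let $U_\hbar$ and $\sD_\hbar(X^\vee)$ be the Rees algebras of $U(\fg^\vee)$ and of the differential operators on $X^\vee$. They are dg-algebras with zero differential, with $\hbar$ and vector fields in degree $2$. Our main result is the following.

\begin{thm}[Theorem \ref{main}]\label{main intro}
There are equivalences of dg-categories
\begin{align*}
(1)\quad& D_c(G(\mO)\backslash\cX)\is\Perf(T^*X^\vee[2]/G^\vee)\is\bigoplus_{i\in\cI}\Perf^{K_i^\vee}(\Sym(\fp_i^\vee[-2])),\\
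(2)\quad& D_c(G(\mO)\rtimes\Gm\backslash\cX)\is\Perf^{G^\vee}(\sD_\hbar(X^\vee))\is\bigoplus_{i\in\cI}\Perf(U_\hbar,K_i^\vee),
\end{align*}
compatible with the actions of the derived Satake category of $G$. Under (2), the simple perverse sheaves correspond to the modules $U_\hbar\otimes_{U_\hbar(\fk_i^\vee)}\tau[\hbar]$, where $\tau$ is an irreducible representation of some $K_i^\vee$.
\end{thm}

Parts (1) and (2) are \cite[Conjectures 2.7 and 2.8]{C2}. According to \cite[Remark 2.9]{C2}, Davis made similar conjectures independently. It is explained in \cite{C2} how (1), together with the Matsuki equivalence for loop groups and Koszul duality, leads to geometric Langlands on the twistor $\bP^1$. Setting $\hbar=1$ in (2) gives a constructible description of Harish-Chandra modules, for all infinitesimal characters at once.

\begin{corollary}\label{HC intro}
Let $E$ be the category whose objects are the $G(\mO)$-equivariant perverse sheaves on $\cX$ and whose morphisms are the $G(\mO)\rtimes\Gm$-equivariant Ext groups specialized at $\hbar=1$. The category of right $E$-modules is equivalent to the product over $i\in\cI$ of the categories of $(\fg^\vee,K_i^\vee)$-modules.
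\end{corollary}

\begin{remark}
For $G=H\times H$ with the swap involution, Theorem \ref{main intro} is the theorem of Bezrukavnikov and Finkelberg \cite{BF}, which we use. The quasi-split blocks and some real forms of $GL_n$ are treated in \cite{C1} and \cite[\S5]{C2}. The $t$-exactness of the Hecke action, and a $\Rep(G^\vee)$-linear equivalence between the abelian categories, are announced in \cite[Theorem 2.6]{C2} as forthcoming work of Chen and Yi. We do not rely on that announcement. We also do not prove that our bijection on simple objects agrees with the minimal $K$-type bijection of \cite{CY3}; we match only the trivial $K$-types.
\end{remark}

The proof follows the plan of \cite{CMNO,CO}: parity vanishing, computation of an Ext algebra, and formality. The parity and purity theorems are due to Chen and Yi \cite{CY2}. The Ext algebra needs a different method, because for a real form that is not quasi-split the relevant sheaves have no global cohomology. For each $i$ we construct a clean sheaf $\cF_i$. We show by equivariant localization that its Ext algebra is commutative modulo $\hbar$. We then identify the spectrum with $T^*(G^\vee/K_i^\vee)$ using its Poisson structure and Losev's proof of the Knop conjecture. No rank one computation is needed. Finally, a count against the Langlands classification shows that the $\cF_i$ generate.

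As in \cite{CO}, we obtain a formula for $\IC$-stalks. The sheaf $\cF_i$ is supported on the closure of the orbit of a point $x_i$. Its stalk at $x_i$ is a character $\chi_i$ of the component group of the stabilizer, placed in some degree $-d_i$. Let $\on{Harm}^k$ be the harmonic polynomials of degree $k$ on $\fp_i^\vee$.

\begin{thm}[Theorem \ref{stalks}]\label{stalks intro}
Let $\IC_\tau$ be the simple perverse sheaf attached to an irreducible representation $\tau$ of $K_i^\vee$. Then
\[\sum_k\,[\mathscr H_{x_i}^{-d_i-2k}(\IC_\tau):\chi_i]\,q^k=\sum_k\,[\on{Harm}^k:\tau]\,q^k.\]
\end{thm}

For the Lorentz and octonionic real forms of $G^\vee$, these are the generalized exponents of $SO_{2n-1}$ acting on $\bC^{2n-1}$ and of $F_4$ acting on $\bC^{26}$.

\section{Notation related to loop spaces and real groups}

\subsection{Loop symmetric spaces}\label{orbits}
Let $T$ be the torus of the pinning, $W$ the Weyl group and $\Gr=G(F)/G(\mO)$. The group $G(F)$ acts transitively on $\cX(\bC)$. We let $z\in\Gm$ act by $t\mapsto z^2t$, and let $\hbar$ be the Chern class of the character $z^2$.

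The ind-scheme $\cX$ is placid \cite[\S4]{CY2}. We write
\[D=D_c(G(\mO)\backslash\cX),\qquad D_\hbar=D_c(G(\mO)\rtimes\Gm\backslash\cX)\]
for the categories of constructible complexes of $\bC$-vector spaces supported on finitely many orbits. We use $*$-pullbacks; this is equivalent to the $!$-theory \cite[\S2.3]{C2}. Ext groups in $D$ and $D_\hbar$ are denoted $\Ext^*$ and $\Ext_\hbar^*$.

By \cite{CY2,CY3}, the $G(\mO)$-orbits on $\cX$ correspond to the $G$-conjugacy classes of pairs
\begin{equation}\label{pairs}
(\lambda,y),\qquad \lambda:\Gm\to G,\quad y\in G\theta_0\subset G\rtimes\langle\theta_0\rangle,\quad y\lambda=-\lambda,\quad y^2=\lambda(-1).
\end{equation}
The orbit $\cX_x$ attached to $(\lambda,y)$ is that of $x=t^\lambda y\theta_0^{-1}$. Put $\theta_x=\on{Ad}(x)\circ\theta$. The stabilizer
\[J_x=(G(\mO)\cap t^\lambda G(\mO)t^{-\lambda})^{\theta_x}\]
is an extension of $Z_x=Z_G(\lambda,y)$ by a pro-unipotent group. The group $\pi_0(Z_x)$ is an elementary abelian $2$-group.

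The stabilizer in $G(\mO)\rtimes\Gm$ has reductive quotient $Z_x\times\Gm$, the second factor being $z\mapsto(\lambda(z)^{-1},z)$. So equivariant local systems are automatically $\Gm$-equivariant. Moreover $H^*_{G\times\Gm}(\on{pt})=\bC[\ft]^W[\hbar]$ acts on them by restriction to the elements
\begin{equation}\label{support}
\nu-\hbar\lambda/2,\qquad \nu\in\on{Lie}Z_x.
\end{equation}

\subsection{The Hecke action}\label{Hecke}
Let $V\mapsto\IC_V$ be the geometric Satake equivalence \cite{MV}. We write $\IC_\nu$ when $V=V_\nu$ is irreducible of highest weight $\nu$. By \cite{BF}, the $G(\mO)\rtimes\Gm$-equivariant Ext groups between the $\IC_V$ are the morphisms between the Harish-Chandra bimodules $U_\hbar\otimes V$. This identification is monoidal, and it matches $\bC[\ft]^W[\hbar]$ with the center of $U_\hbar$.

The Satake category acts on $D$ and $D_\hbar$ by convolution, and
\begin{equation}\label{stalk formula}
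(\IC_V\star\cA)_x=H^*(\Gr,\IC_V\otimes q_x^*\cA),\qquad q_x(g)=g^{-1}\cdot x.
\end{equation}
For $\cF\in D_\hbar$ we consider the de-equivariantized extension algebra
\[A(\cF)=\bigoplus_{V\ \text{irreducible}}\Ext_\hbar^*(\IC_V\star\cF,\cF)\otimes V.\]
It is an algebra in Harish-Chandra bimodules. Explicitly, it is a graded $\bC[\hbar]$-algebra with a $G^\vee$-action and an equivariant homomorphism $\mu:U_\hbar\to A(\cF)$ such that
\begin{equation}\label{moment}
[\mu(\xi),a]=\hbar\,\xi\cdot a\qquad(\xi\in\fg^\vee,\ a\in A(\cF)).
\end{equation}
As a module over the bimodules $U_\hbar\otimes V$, the graded category of the objects $\IC_V\star\cF$ is the category of equivariant free modules $A(\cF)\otimes V$.

\subsection{Real groups}\label{real groups}
The involution $\theta^\vee$ is the composition of the pinned involution induced by $\theta_0$, the Chevalley involution, and conjugation by the element of the adjoint torus on which all simple roots equal $-1$. The set $\cI$ indexes the pure inner forms of the quasi-split real group with $L$-group $G\rtimes\langle\theta_0\rangle$, and the $K_i^\vee$ are their complexified maximal compact subgroups \cite{AT}.

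A pair \eqref{pairs} is the same thing as a homomorphism from the maximal compact subgroup of the Weil group $W_\bR$ to the $L$-group. So the Langlands classification takes the following form.

\begin{thm}[\cite{ABV,Sh}]\label{LLC}
The irreducible $(\fg^\vee,K_i^\vee)$-modules, for all $i\in\cI$ together, correspond bijectively to the $G$-conjugacy classes of quadruples $(\lambda,y,\nu,\chi)$. Here $(\lambda,y)$ is as in \eqref{pairs}, $\nu\in\on{Lie}Z_x$ is semisimple, and $\chi$ is a character of the component group of the centralizer of $\nu$ in $Z_x$. The infinitesimal character is $\lambda/2+\nu$. The constituents of a representation unitarily induced from a discrete series of a Levi subgroup correspond to the extensions of the character attached to that discrete series.
\end{thm}

We use the Whittaker normalization of this bijection.

\subsection{Basic pairs}\label{basic}
Fix $i\in\cI$ and write $K^\vee=K_i^\vee$. The Satake diagram gives a standard parabolic subgroup $P^\vee=L^\vee N^\vee$, which we may assume to be a minimal split parabolic for the involution defining $K^\vee$. The group $M^\vee=L^\vee\cap K^\vee$ contains $[L^\vee,L^\vee]$.

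Let $L\subset G$ be the dual Levi subgroup, with longest Weyl element $w_L$. Let $S=(Z(L)^{\theta_0})^\circ$, with Lie algebra $\fs$. Then $L=Z_G(S)$, and $N_G(S)/L$ is the little Weyl group. The character group of the torus $L^\vee/M^\vee$ is
\[\Lambda=(1+w_L\theta_0)X_*(T),\qquad 2X_*(S)\subset\Lambda\subset X_*(S).\]
Let $\Lambda^+$ be its set of dominant elements. The Cartan--Helgason theorem \cite[\S26]{Ti} says that
\begin{equation}\label{CH}
\bC[G^\vee/K^\vee]\is\bigoplus_{\nu\in\Lambda^+}V_\nu.
\end{equation}

Let $\varphi:SL_2\to L$ be the principal homomorphism given by the pinning, and let $\rho$ be half the sum of the positive coroots of $L$. Put
\[\lambda=2\rho,\qquad y=\varphi\begin{pmatrix}0&1\\-1&0\end{pmatrix}\theta_0,\]
and let $x=x_i$ be the corresponding point of $\cX$. It depends only on $L$. The element $y$ acts on $T$ by $w_L\theta_0$, and so by $-1$ on the roots of $L$.

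The pair $(\lambda,y)$ is the parameter of the trivial representation of the real form of $L^\vee$, which is compact modulo its center. Hence it is also the parameter of the spherical principal series with continuous parameter zero. Let $\chi_i$ be the character of $\pi_0(Z_x)$ attached to this principal series, which is irreducible \cite{Ko}. The following hold.
\begin{enumerate}
\item[(B1)] $Z_x\cap L=T^y$, the torus $S=(T^y)^\circ$ is maximal in $Z_x$, and $\pi_0(T^y)=\pi_0(Z_x)$.
\item[(B2)] $N_{Z_x}(S)$ maps onto $N_G(S)/L$.
\item[(B3)] $\chi_i(\alpha^\vee(-1))=-1$ for each simple root $\alpha$ of $L$.
\end{enumerate}
The first two claims in (B1) hold because $\lambda$ is regular in $L$. The third is the irreducibility just quoted, by Theorem \ref{LLC}. For (B2), an element of $N_G(S)/L$ has a $\theta_0$-fixed representative in $W$ permuting the simple roots of $L$, and its Tits lift commutes with $\varphi$ and $\theta_0$. Property (B3) says that the simple roots of $L^\vee$ are compact.

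\begin{definition}
A \emph{basic pair} is a pair $(x,\chi)$, where $x=x_i$ for some $i$ and $\chi$ is any character of $\pi_0(Z_x)$ satisfying (B3).
\end{definition}

\section{Parity vanishing and $t$-exactness}

A dimension theory $\delta$ on $\cX$ defines a perverse $t$-structure on $D$. We recall the following theorem of Chen and Yi; see also \cite[\S2.3]{C2}.

\begin{thm}[\cite{CY2}]\label{CY}
The codimension of an orbit in the closure of another is even. Simple perverse sheaves in $D$ are pointwise pure, and their stalks at $x$ vanish in degrees not congruent to $\delta(\cX_x)$ modulo $2$. The category of perverse sheaves is semisimple.
\end{thm}

We record the standard consequences, as in \cite{JMW}.

\begin{lemma}\label{parity}
Let $\cA,\cB$ be perverse.
\begin{enumerate}
\item $\Ext_\hbar^*(\cA,\cB)$ is even, pure, finitely generated over $\bC[\ft]^W[\hbar]$ and free over $\bC[\hbar]$. Its quotient by $\hbar$ is $\Ext^*(\cA,\cB)$.
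\item Restriction to an open union of orbits is surjective on $\Ext^*_\hbar(\cA,\cB)$. The kernel is spanned by morphisms factoring through shifts of simple perverse sheaves supported on the complement.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j$ be the inclusion of an orbit. The cohomology of $BZ_x$ is even, so $j^*\cA$ and $j^!\cB$ are sums of shifts of local systems. Hence $\Ext_\hbar^*(j^*\cA,j^!\cB)$ has the properties in (1). The long exact sequences of the orbit filtration therefore break up. This gives (1) and the surjectivity.

Suppose a morphism vanishes off a closed union of orbits $Z$, and let $j$ be an open orbit of $Z$. Near this orbit the morphism comes from a map $j^*\cA\to j^!\cB$. That map is a sum of maps factoring through shifts of local systems $\cL$. By surjectivity, the factors extend to morphisms $\cA\to\IC(\cL)[n]$ and $\IC(\cL)[n]\to\cB[m]$. Subtract the composites and induct on $Z$.
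\end{proof}

The next proof is the nearby cycles argument of \cite{Ga}, adapted to the involution.

\begin{prop}\label{exact}
There is a dimension theory for which the functors $\IC_V\star-$ are $t$-exact.
\end{prop}

\begin{proof}
For a $G$-bundle $\cE$ on $\bP^1$, let $\theta^*\cE$ be its pullback under $t\mapsto-t$, twisted by $\theta_0$. Let $\cQ\to\mathbb A^1$ classify triples $(u,\cE,\gamma)$, where $\gamma:\theta^*\cE\to\cE$ is an isomorphism away from $\{0,u,-u\}$ with $\gamma\circ\theta^*\gamma=1$. We require the resulting equivariant structure on the fiber at $\infty$ to be trivial. After bounding the poles of $\gamma$, this is an algebraic stack locally of finite type.

Restriction to the disc at $0$ defines a map $\cQ_0\to G(\mO)\backslash\cX$. It is surjective since $G(F)$ is transitive on $\cX$. It is formally smooth since $\bP^1\setminus\{0\}$ is affine. Thus the preimage of an orbit closure is smooth over each finite type approximation of that closure. The preimage of an orbit is equidimensional by the equivariant Riemann--Roch formula, and we let $\delta$ be its dimension. An object of $D$ is then perverse if and only if its pullback to $\cQ_0$ is.

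Let $\widetilde\cQ$ classify a point $u\in\mathbb A^1$, a point $(\cE',\gamma')\in\cQ_0$, and a modification $\cE$ of $\cE'$ at $u$. It is a $\Gr$-bundle over $\cQ_0\times\mathbb A^1$. For perverse $\cA$, it carries the twisted product $\cB$ of $\cA$ and $\IC_V$. This complex is locally acyclic over $\mathbb A^1$ and perverse on the fibers.

Transporting $\gamma'$ to $\cE$ gives a map $m:\widetilde\cQ\to\cQ$, proper on the support of $\cB$. It is an isomorphism over $u\neq0$: one recovers $\cE'$ by gluing $\cE$ away from $u$ to $\theta^*\cE$ near $u$, using $\gamma$. So $m_*\cB$ is locally acyclic over $\mathbb A^1$, and perverse on the nonzero fibers. Its restriction to $\cQ_0$ is therefore a complex of nearby cycles, hence perverse. By base change, this restriction is the pullback of $\IC_V\star\cA$.
\end{proof}

We use this dimension theory from now on.

\section{Clean objects}

Fix a basic pair $(x,\chi)$. Let $\cF$ be the extension by zero of the local system $\chi$ on $\cX_x$, shifted by $\delta(\cX_x)$. We show that $\cF$ is clean by relating it to a non-parity local system of Lusztig and Vogan \cite{LV}.

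Identify $\eta\in X_*(T)$ with the vertex of the standard apartment fixed by $t^\eta G(\mO)t^{-\eta}$. The involution $\theta_x$ acts on the apartment by $\eta\mapsto2\rho+y\eta$, with fixed locus $\rho+\fs_\bR$. Choose a general point $p$ of this locus close to $\rho$. Its parahoric subgroup $\bfP$ is $\theta_x$-stable. If $\bfP^+$ is the pro-unipotent radical, then $\bfP/\bfP^+$ has the root system of $L$. Since $\rho$ is regular for $L$, the group
\[\bfI=\bfP^+(\bfP\cap G(\mO))\]
is an Iwahori subgroup. Its closed alcove contains $p$ and $\rho$.

The closed subset $\cX\cap\bfP x$ is a finite union of open and closed $\bfP$-orbits, so $\bfP\cdot x$ is closed in $\cX$. The $\bfI$-orbits on $\bfP\cdot x$ are the Borel orbits on a symmetric variety for $\bfP/\bfP^+$. As $y$ negates the roots of $L$, the orbit $\bfI\cdot x$ is open in $\bfP\cdot x$. Its stabilizer is $T^y\ltimes(\bfP^+)^{\theta_x}$. Let $\cC$ be the extension by zero of the local system $\chi|_{T^y}$ on this orbit.

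Consider the $\bP^1$-fibration attached to a simple root $\alpha$ of $L$. The open orbit meets a fiber in the empty set or in $\bC^\times$, where the monodromy is $\chi(\alpha^\vee(-1))=-1$. So the direct image of $\cC$ vanishes, and by duality so does that of the $*$-extension.

It follows that the two extensions agree. Otherwise, choose an orbit that is open in the support of their cone. It is not the open orbit, so one of the $\bP^1$-fibrations is finite on it. The direct image of the cone along that fibration would be nonzero. Thus $\cC$ is a shift of a simple perverse sheaf.

For an $\bfI$-equivariant complex $\cS$ on $\Gr$ with bounded support, let $\Av(\cS)\in D$ be the direct image of $\cC\boxtimes\cS$ along
\[\bfI\backslash(\bfP\cdot x\times\Gr)\to G(\mO)\backslash\cX,\qquad(\gamma,g)\mapsto g^{-1}\cdot\gamma.\]
This map is finitely presented and proper on the support. So $\Av$ takes $\IC$-complexes to semisimple complexes, by the decomposition theorem. We have $\IC_V\star\Av(\cS)=\Av(\cS*\IC_{V^*})$. Let $\Delta_\eta$ be the extension by zero of the constant sheaf on the orbit $\bfI t^\eta\subset\Gr$.

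\begin{lemma}\label{Av}
\begin{enumerate}
\item $\Av(\cS)=0$ if $\cS$ is equivariant for a parahoric $\bfI\subsetneq\bfP'\subset\bfP$. In particular, $\Av(\Delta_\eta)=0$ if $\eta-\rho$ is orthogonal to a root of $L$.
\item Suppose that $\eta=0$, or that $G=L$ and $\eta$ is antidominant. Then $\Av(\Delta_\eta)$ is extended by zero from the orbit of $t^{-\eta}\cdot x$.
\item Up to shift, the restriction of $\Av(\Delta_0)$ to $\cX_x$ is $\chi\otimes H_c^*(J_x/J_x\cap\bfI)$. If $G=L$, then $\Av(\Delta_0)$ is a shift of $\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (1) follows from the vanishing of the direct images of $\cC$. If $\eta-\rho$ is singular, then $\bfP t^\eta$ fibers over a partial flag variety of $\bfP/\bfP^+$ other than the full one. Every Schubert variety there is stable under a minimal parabolic. The corresponding $\IC$-complexes, extended by zero from $\bfP t^\eta$, generate $\Delta_\eta$. This proves (1).

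In case (2) we have $\bfI t^\eta=\bfP^+t^\eta$. We claim that $(\bfP^+)^{\theta_x}$ acts transitively on this affine space. The tangent space at $t^\eta$ is spanned by the root vectors $e_a$ for the affine roots with $a(p)>0>a(\eta)$. The midpoint of $\eta$ and $\theta_x\eta$ is $\rho$ if $\eta=0$. If $G=L$, it differs from $p$ by a central vector. In both cases $a\geq0$ at the midpoint, so $a(\theta_x\eta)>0$. Hence $\theta_xe_a$ fixes $t^\eta$, and $e_a+\theta_xe_a$ gives the same tangent vector as $e_a$. So the orbit of $(\bfP^+)^{\theta_x}$ is open. Being a unipotent orbit, it is also closed.

Thus $\cC\boxtimes\Delta_\eta$ is extended by zero from a single $\bfI$-orbit, which proves (2). For $\eta=0$ the stabilizer is $J_x\cap\bfI$, which gives the first claim of (3). If $G=L$, then $J_x\subset\bfI$, because $J_x$ fixes the segment from $0$ to $2\rho$.
\end{proof}

\begin{prop}\label{clean}
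The complex $\cF$ is a self-dual simple perverse sheaf, and it is also the $*$-extension from $\cX_x$.
\end{prop}

\begin{proof}
Let $\bfI t^\eta$ lie in the closure of $\bfI t^0$. Then $\eta$ is obtained from $0$ by a sequence of reflections, each moving towards the alcove of $\bfI$. So $|\eta-\rho|\leq|\rho|$ for a $W$-invariant norm.

The vector $\eta-\rho$ pairs integrally with the roots of $L$. If it is regular for $L$, its projection to the span of the coroots of $L$ has norm at least $|\rho|$, with equality only for Weyl conjugates of $\rho$. Hence $\eta-\rho\in W_L\rho$, that is, $t^\eta\in\bfP t^0$. As $\bfI t^0$ is closed in $\bfP t^0$, we get $\eta=0$.

By Lemma \ref{Av}(1), $\Av(\Delta_0)$ is therefore a shift of $\Av(\IC(\overline{\bfI t^0}))$, and so it is semisimple. By Lemma \ref{Av}(2) and (3), a shift of $\cF$ is one of its summands. Thus $\cF$ is simple. Since $\chi^2=1$, it is self-dual, and the last claim follows.
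\end{proof}

Consequently, for all $\cA\in D$,
\begin{equation}\label{costalk}
\Ext^*(\cA,\cF)=\Ext^*_{Z_x}(\cA_x,\chi[\delta(\cX_x)]),
\end{equation}
and similarly with loop rotation.

We next treat the case where the real form is compact modulo its center. The argument is a version of the geometric Casselman--Shalika formula \cite{Lu,FGV}.

\begin{prop}\label{compact}
Suppose $G=L$. Let $\cF,\cF'$ be attached to basic pairs $(x,\chi)$, $(x,\chi')$, and let $V$ be irreducible. Then $\Ext^*(\IC_V\star\cF,\cF')=0$ unless $\chi=\chi'$ and $V$ is a character in $\Lambda$. There is an $L^\vee$-equivariant isomorphism of algebras
\[A(\cF)/\hbar\is\bC[L^\vee/M^\vee]\otimes\bC[\fs].\]
\end{prop}

\begin{proof}
Let $e_\eta$ be the function on $\cX$ given by the Euler characteristics of the stalks of $\Av(\Delta_\eta)$. Let $s$ be a simple reflection of $\bfP/\bfP^+$, acting on the apartment with center $\rho$. The union of $\bfI t^\eta$ and $\bfI t^{s\eta}$ is an orbit of a minimal parahoric. So $e_{s\eta}=-e_\eta$ by Lemma \ref{Av}(1).

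Euler characteristics can be computed on $T$-fixed points. Hence the stalk of $\Delta_0*\IC_{V^*}$ at $t^\eta$ has Euler characteristic $\pm\dim V^*(\eta)$, with a sign independent of $\eta$. By Lemma \ref{Av}(3) and Weyl's character formula, the Euler characteristic function of $\IC_V\star\cF$ is
\[\pm\sum_\eta\dim V^*(\eta)\,e_\eta=\pm e_{\eta_0},\]
where $\eta_0$ is the lowest weight of $V^*$.

By Lemma \ref{Av}(2), $e_{\eta_0}$ is supported on an orbit whose cocharacter \eqref{pairs} is $2\rho-\eta_0+y\eta_0$. Its pairing with a simple root $\alpha$ is $2-2\langle\alpha,\eta_0\rangle$. If $\dim V>1$, this orbit is not $\cX_x$. The stalk $(\IC_V\star\cF)_x$ then has Euler characteristic zero. It vanishes by Proposition \ref{exact} and Theorem \ref{CY}, and we apply \eqref{costalk}.

If $V$ is a character $\nu$, then $\IC_V\star-$ is translation by the central element $t^\nu$. It does not change the character of $T^y$. It preserves $\cX_x$ if and only if $y\nu=\nu$ and $\nu(-1)\in(1-y)T$, which is equivalent to $\nu\in\Lambda$. In that case the Ext group is free of rank one over $H_{T^y}^*(\on{pt})=\bC[\fs]$.

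It remains to compute products. Choose an additive section $\nu\mapsto\eta_\nu$ of $1+y:X_*(T)\to\Lambda$, and put
\begin{equation}\label{nnu}
n_\nu=t^{\eta_\nu}\theta_x(t^{\eta_\nu})\in t^\nu T.
\end{equation}
This element fixes $x$, so it gives an isomorphism $\IC_\nu\star\cF\is\cF$. Since $n_\nu n_{\nu'}=n_{\nu+\nu'}$, these isomorphisms multiply as in the group algebra $\bC[\Lambda]=\bC[L^\vee/M^\vee]$.
\end{proof}

\section{Equivariant localization}

We return to general $G$. Put $A=A(\cF)$ and $\bar A=A/\hbar A$. By Lemma \ref{parity} and Proposition \ref{exact}, $A$ is flat over $\bC[\hbar]$ and lies in even nonnegative degrees. The algebra $\bar A$ is the analogous algebra formed in $D$.

The fixed locus of $S$ on $\cX$ is the loop symmetric space $\cX_L$ of $(L,\theta_0)$. Let $\iota:L(\mO)\backslash\cX_L\to G(\mO)\backslash\cX$ be the natural map. We also write $\iota$ for the inclusion $\Gr_L\to\Gr$. Maximal tori of $J_x$ are conjugate, so (B1) and (B2) show that $\cX_x\cap\cX_L$ is the single orbit $L(\mO)\cdot x$. Hence $\iota^*\cF$ is, up to shift, the clean sheaf $\cF_L$ attached to the basic pair $(x,\chi)$ for $L$.

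Let $f\in H_L^*(\on{pt})$ be the product of the roots of $G$ outside $L$, and let $\fs^\circ\subset\fs$ be the nonempty open subset where $f\neq0$. The localization technique in the next proof is that of \cite{GR}.

\begin{prop}\label{localization}
\begin{enumerate}
\item There is a $G^\vee$-equivariant injective homomorphism of algebras $\bar A\to\bC[G^\vee/M^\vee\times\fs^\circ]$. In particular, $\bar A$ is a commutative domain.
\item Let $\cF'$ be attached to a basic pair $(x,\chi')$ with $\chi'\neq\chi$. Then $\Ext^*(\IC_V\star\cF,\cF')=0$ for all $V$.
\end{enumerate}
\end{prop}

\begin{proof}
Restriction from $\Gr$ to $\Gr_L$ in \eqref{stalk formula} gives a natural map
\[\iota^*(\cS\star\cA)\to\iota^*\cS\star\iota^*\cA,\]
compatible with associativity. The stalks of its cone are computed on $\Gr\setminus\Gr_L$. A semisimple element of $\on{Lie}L$ at which $f\neq0$ has no fixed point there. By the localization theorem, the map is an isomorphism after inverting $f$.

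For the same reason, the natural map from the constant term of $\IC_V$ to $\iota^*\IC_V$ is an isomorphism after inverting $f$. This map is defined over the Beilinson--Drinfeld Grassmannian, so it is monoidal in $V$. The constant term functor corresponds to restriction from $G^\vee$ to $L^\vee$, with the part of central weight $\nu$ shifted by $\pm\langle2\rho_G-2\rho_L,\nu\rangle$ \cite[\S5.3]{BD}. Here $2\rho_G$ and $2\rho_L$ are the sums of positive roots. These shifts are even for $\nu\in\Lambda$, since $2\rho_G-2\rho_L$ is fixed by $y$, so they cause no signs below.

Ignoring shifts, we obtain maps
\[\Ext^*(\IC_V\star\cF,\cF')\to\Ext^*(\IC_{V|_{L^\vee}}\star\cF_L,\cF_L')[f^{-1}],\]
for $\chi'$ equal to $\chi$ or not. They are compatible with composition and tensor products.

They are also injective. By \eqref{costalk}, such a map is restriction from $Z_x$-equivariant to $T^y$-equivariant cohomology of a point, followed by inversion of $f$. The first step is injective because $S$ is a maximal torus of $Z_x$. The second is injective because the $T^y$-equivariant group is free over $\bC[\fs]$, by parity.

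Now (2) follows from Proposition \ref{compact} and (B1). For $\chi'=\chi$, that proposition gives an $L^\vee$-equivariant homomorphism $\bar A\to\bC[L^\vee/M^\vee\times\fs^\circ]$ whose kernel contains no nonzero $G^\vee$-submodule. Frobenius reciprocity gives (1).
\end{proof}

We also need a supply of classes of degree zero. Call $\nu\in\Lambda$ \emph{regular} if $Z_G(\nu)=L$.

\begin{lemma}\label{extremal}
Suppose that $\nu\in\Lambda^+$ is regular or lies in $2X_*(S)$. Then $V_\nu$ occurs in $A^0$.
\end{lemma}

\begin{proof}
In this proof we shift $\cF$ so that its stalk at $x$ is in degree $0$. Put
\[d=\dim\Gr^\nu,\qquad Z=q_x^{-1}(\cX_x)\cap\overline{\Gr^\nu}.\]
For an equivariant local system $\cL$ on $\cX_x$, the stalk at $x$ of $\IC_\nu\star j_!\cL$ is $H_c^*(Z,\IC_\nu\otimes q_x^*\cL)$. By Proposition \ref{exact}, it vanishes in positive degrees. For $\cL=\chi$, the multiplicity of $\chi$ in degree zero is the multiplicity of $\cF$ in $\IC_\nu\star\cF$. We must show that it is nonzero.

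Let $U$ be a smooth open subset of $Z\cap\Gr^\nu$ of pure dimension $d'$, and put $k=2d'-d$. Then the map
\begin{equation}\label{weights}
H_c^k(U,\IC_\nu\otimes q_x^*\cL)\to H_c^k(Z,\IC_\nu\otimes q_x^*\cL)
\end{equation}
is injective. Indeed, normalize $\IC_\nu$ to have weight zero. The source is a top cohomology group, pure of weight $k$, while $H_c^{k-1}(Z\setminus U)$ has weights less than $k$. Taking $\cL$ trivial, we see that $\dim(Z\cap\Gr^\nu)\leq d/2$.

The point $t^\nu$ lies in $Z$, since it is the image in $\Gr$ of a $\theta_x$-fixed element $n\in t^\nu T$. We take $n=t^\nu$ if $\nu\in2X_*(S)$, and $n=n_\nu$ as in \eqref{nnu} otherwise. Let $U=J_xt^\nu\subset Z\cap\Gr^\nu$.

We claim that $\dim U=d/2$. Put $\fg_\eta=\on{Ad}(t^\eta)\fg(\mO)$. The tangent space to $U$ at $t^\nu$ is the $\theta_x$-fixed part of
\[(\fg_0\cap\fg_\lambda)/(\fg_0\cap\fg_\lambda\cap\fg_\nu\cap\fg_{\lambda+\nu}).\]
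Each root $\alpha$ with $\langle\alpha,\nu\rangle>0$ contributes $\langle\alpha,\nu\rangle$ consecutive powers of $t$ to this quotient, so its dimension is $d$. Only roots with $y\alpha=\alpha$ contribute to the trace of $\theta_x$. For these, $\langle\alpha,\nu\rangle$ is even because $\nu\in(1+y)X_*(T)$, and $\theta_x$ acts on consecutive powers of $t$ with alternating signs. So the trace is zero, and the claim follows.

Since $U$ is $J_x$-homogeneous and has the maximal possible dimension, it is open in $Z$. The stabilizer of $t^\nu$ in $J_x$ is an extension of $Z_x\cap Z_G(\nu)$ by a pro-unipotent group. The local system $q_x^*\chi$ on $U$ is given by the character $h\mapsto\chi(n^{-1}hn)$ of this stabilizer. In both of our cases $n$ commutes with $Z_x\cap Z_G(\nu)$; for regular $\nu$ this group is $T^y$. So $q_x^*\chi|_U$ is the constant local system, with $J_x$ acting through $\chi$. Therefore $\chi$ occurs in the source of \eqref{weights}, with $k=0$.
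\end{proof}

\section{Ext algebras}

\begin{thm}\label{Ext}
For every basic pair there is a $G^\vee$-equivariant isomorphism of graded $\bC[\hbar]$-algebras
\[A(\cF)\is\sD_\hbar(G^\vee/K^\vee),\]
compatible with the homomorphisms from $U_\hbar$.
\end{thm}

\begin{proof}
Put $r=\dim N^\vee+\dim\fs$. Then $\dim(G^\vee/M^\vee\times\fs^\circ)=2r$.

\emph{Step 1: $A^0$ is the ring of functions on a homogeneous space.}
The algebra $A^0=\bar A^0$ is a commutative domain by Proposition \ref{localization}. A nonzero morphism $\IC_V\star\cF\to\cF$ of degree zero has a section, by semisimplicity. By adjunction, the section gives a morphism $\IC_{V^*}\star\cF\to\cF$, and the product of the two has invariant component $1$. So $A^0$ has no proper nonzero $G^\vee$-stable ideal.

Since $A^0$ has countable dimension, it has a $\bC$-point. Let $H\subset G^\vee$ be its stabilizer. The orbit map embeds $A^0$ in $\bC[G^\vee/H]$. Choose a finitely generated $G^\vee$-stable subalgebra for which the point has the same stabilizer. Then $G^\vee/H$ is open in its spectrum, and the ideal of the boundary generates the unit ideal of $A^0$. We get a map $\Spec A^0\to G^\vee/H$ inverse to the orbit map. Thus $Y=\Spec A^0=G^\vee/H$, and $H$ is reductive.

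Let $\Gamma$ be the monoid of highest weights in $A^0$. Let $P(Y)$ be the largest standard parabolic subgroup of which all elements of $\Gamma$ are characters. By the local structure theorem \cite[\S\S4--5]{Ti},
\[\dim Y=c(Y)+\on{rank}\Gamma+\dim G^\vee/P(Y),\]
where $c(Y)\geq0$ is the complexity. Lemma \ref{extremal} shows that $\on{rank}\Gamma\geq\dim\fs$ and $P(Y)\subset P^\vee$. Hence $\dim Y\geq r$. If equality holds, then $Y$ is spherical, $\on{rank}\Gamma=\dim\fs$ and $P(Y)=P^\vee$.

\emph{Step 2: $\Spec\bar A=T^*Y$.}
This step is an algebraic version of the Hamiltonian induction argument in \cite[\S3]{BZSV}. The commutator in $A$, divided by $\hbar$, gives a Poisson bracket of degree $-2$ on $\bar A$. Let $\mathfrak n\subset A^0$ be the ideal of the base point, and put $A_1=\bar A/\mathfrak n\bar A$. Then
\[\bar A=(\bC[G^\vee]\otimes A_1)^H.\]
The algebra $A_1$ is reduced and nonnegatively graded, with $A_1^0=\bC$.

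For $a\in\mathfrak n$, the derivation $\{a,-\}$ kills $A^0$ for degree reasons. So it descends to $A_1$, where it depends only on the class of $a$ in $\mathfrak n/\mathfrak n^2=(\fg^\vee/\fh)^*$. These derivations commute with each other. They are locally nilpotent because they lower the degree. By \eqref{moment}, the derivation attached to $a$ sends $\mu(\xi)$ to the constant $\pm\langle da,\xi\rangle$.

Choose an $H$-stable complement $\fq$ to $\fh$ in $\fg^\vee$. Taylor expansion gives
\[A_1=C\otimes\Sym(\fq),\]
where $C$ is the common kernel of the derivations.

Let $C'\subset C$ be a finitely generated graded $H$-stable subalgebra. Then $(\bC[G^\vee]\otimes C'\otimes\Sym\fq)^H$ is a finitely generated subalgebra of $\bar A$, of dimension $2\dim Y+\dim C'$. By Proposition \ref{localization}, this number is at most $2r$. So $\dim Y=r$ and $\dim C'=0$. As $C'$ is reduced and graded with degree zero part $\bC$, we get $C'=\bC$. Therefore $C=\bC$.

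In particular, $\mu(\fh)$ vanishes in $A_1$, since it lies in the degree two part of $C$. So $\Spec\bar A=T^*Y$, and $\mu$ is its moment map.

\emph{Step 3: $Y\is G^\vee/K^\vee$.}
By Steps 1 and 2, $Y$ is spherical and $P(Y)=P^\vee$. The lattice $\Lambda'$ generated by $\Gamma$ contains $\Lambda$ with finite index, because the regular elements of $\Lambda^+$ generate $\Lambda$.

By a theorem of Knop \cite[\S8]{Kn}, the stabilizer of a general point of $T^*Y$ is conjugate to the common kernel $M'\subset L^\vee$ of the elements of $\Lambda'$. We have $M'\subset M^\vee$. On the other hand, Proposition \ref{localization} gives a dominant equivariant map $G^\vee/M^\vee\times\fs^\circ\to T^*Y$. So $M^\vee$ is conjugate to a subgroup of $M'$. Hence $M'=M^\vee$ and $\Lambda'=\Lambda$.

Since $Y$ is normal, $\Gamma$ is saturated in $\Lambda$. It contains $2\Lambda^+$ by Lemma \ref{extremal}, so $\Gamma=\Lambda^+$. By \eqref{CH}, $Y$ and $G^\vee/K^\vee$ have the same weight monoid. Losev \cite{Lo} proved that smooth affine spherical varieties with the same weight monoid are equivariantly isomorphic. So we may take $H=K^\vee$.

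\emph{Step 4: quantization.}
By Step 2 and \eqref{moment}, $A$ is the Rees algebra of a $G^\vee$-equivariant algebra of twisted differential operators on $Y$. Such algebras are classified by $K^\vee$-invariant linear forms $\kappa$ on $\fk^\vee$ \cite{BB}. Concretely, an element $\zeta\in(\fk^\vee)^{K^\vee}$ defines an equivariant function $a_\zeta:Y\to\fg^\vee$, and
\begin{equation}\label{kappa}
\langle a_\zeta,\mu\rangle=\kappa(\zeta)\hbar\in A^2.
\end{equation}
We must show that $\kappa=0$.

First, $\kappa$ vanishes on $\fm^\vee$. At $\hbar=1$, the algebra $A^{G^\vee}$ is the endomorphism algebra of $U(\fg^\vee)\otimes_{U(\fk^\vee)}\kappa$. Taking $N^\vee$-coinvariants shows that its support over the center contains the image of $\rho\pm\kappa|_{\fm^\vee}+\fs$ in $\ft/W$. By \eqref{costalk} and \eqref{support}, this support is the image of $\rho+\fs$. Hence $\rho\pm\kappa|_{\fm^\vee}=w\rho$ for some $w\in W$ preserving $\fs$. Now $w\rho$ lies in the span of the coroots of $L$, whereas $\kappa|_{\fm^\vee}$ lies in the center of $\on{Lie}L$. So $\kappa|_{\fm^\vee}=0$.

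Suppose $G^\vee$ is adjoint. Then $\kappa$ can be nonzero only on Hermitian simple factors. For a factor not of tube type, a nonzero character of $\fk^\vee$ is nonzero on $\fm^\vee$. For a factor of tube type, $K^\vee$ has a component acting by $-1$ on the center of $\fk^\vee$. Thus $\kappa=0$.

In general, the central part of $\fk^\vee$ coming from the center of $\fg^\vee$ lies in $\fm^\vee$. So it is enough to treat $\zeta\in V=[\fg^\vee,\fg^\vee]$. Identify $V$ with $V^*$. Then \eqref{kappa} is the composite
\[\cF\xrightarrow{\ \mu\ }\IC_V\star\cF[2]\xrightarrow{\ a_\zeta\ }\cF[2].\]
Let $G_{sc}$ be the simply connected cover of $[G,G]$, and let $\pi$ be the map from its quotient stack to $G(\mO)\backslash\cX$. The functor $\pi^*$ commutes with the Hecke action of the neutral component of $\Gr$, which supports $\IC_V$.

The point $x$ is the image of the basic point $x_{sc}$ of the adjoint real form, and $\chi$ pulls back to a character satisfying (B3). All orbits in $\pi^{-1}(\cX_x)$ have the same cocharacter, so each is open and closed in it. Therefore the corresponding sheaf $\cF_{sc}$ is, up to shift, a summand of $\pi^*\cF$.

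Apply $\pi^*$ to the composite and project to this summand. We obtain $\kappa(\zeta)\hbar$ as a composite of $\mu$ with a degree zero morphism $\IC_V\star\cF_{sc}\to\cF_{sc}$. Every such composite vanishes, by the adjoint case. Hence $\kappa=0$.
\end{proof}

Let $\cF_i$ be the sheaf attached to $(x_i,\chi_i)$. Weakly $G^\vee$-equivariant $\sD_\hbar(G^\vee/K_i^\vee)$-modules are the same as $(U_\hbar,K_i^\vee)$-modules. The free module on $V$ corresponds to $P_{V|_{K_i^\vee}}$, where
\[P_\tau=U_\hbar\otimes_{U_\hbar(\fk_i^\vee)}\tau[\hbar].\]
Every irreducible representation of $K_i^\vee$ occurs in some $V$. So Theorem \ref{Ext} and Section \ref{Hecke} give the following.

\begin{corollary}\label{block}
The simple summands of the perverse sheaves $\IC_V\star\cF_i$ are indexed by the irreducible representations $\tau$ of $K_i^\vee$. Denoting them by $\IC_\tau$, we have $\IC_{\on{triv}}=\cF_i$ and
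\[\Ext_\hbar^*(\IC_\tau,\IC_{\tau'})\is\Hom^*_{U_\hbar,K_i^\vee}(P_\tau,P_{\tau'}).\]
These isomorphisms are compatible with composition, and with the action of the sheaves $\IC_V$ and of all Ext classes between them.
\end{corollary}

\section{Kostant--Rallis polynomials}

\begin{thm}\label{stalks}
Put $d_i=\delta(\cX_{x_i})$. For an irreducible representation $\tau$ of $K_i^\vee$,
\[\sum_k\,[\mathscr H_{x_i}^{-d_i-2k}(\IC_\tau):\chi_i]\,q^k=\sum_k\,[\on{Harm}^k:\tau]\,q^k.\]
\end{thm}

\begin{proof}
By (B1), $\pi_0(Z_{x_i})$ acts trivially on the cohomology of $BZ_{x_i}^\circ$. So \eqref{costalk} and parity show that $\Ext^*(\IC_\tau,\cF_i)$ is free over $\Ext^*(\cF_i,\cF_i)$. The left side counts its generators of degree $2k$. By Corollary \ref{block}, this module is $\Hom_{K_i^\vee}(\tau,\Sym(\fp_i^\vee[-2]))$, over the ring of invariants $\Sym(\fp_i^\vee[-2])^{K_i^\vee}$. By the theorem of Kostant and Rallis \cite{KR}, the right side counts its generators.
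\end{proof}

\section{Derived Satake equivalence for loop symmetric spaces}

It remains to show that the subcategories found in Corollary \ref{block} are mutually orthogonal and exhaust $D_\hbar$.

\begin{lemma}\label{orthogonal}
If $i\neq i'$, then $\Ext_\hbar^*(\IC_V\star\cF_i,\cF_{i'})=0$ for all $V$.
\end{lemma}

\begin{proof}
By Lemma \ref{parity} we may work in $D$. Suppose the Ext group is nonzero, and let $\fs,\fs'\subset\ft$ be the subspaces attached to $i,i'$. By \eqref{costalk}, the group embeds in a free $\bC[\fs']$-module. On the other hand, $\bC[\ft]^W$ acts on it through $\cF_i$, hence through $\bC[\fs]$. So $\fs'\subset W\fs$. Verdier duality and adjunction give the opposite inclusion.

Every element of $\fs_\bR$ is conjugate under the little Weyl group to a dominant element of $\fs_\bR$, and likewise for $\fs'$. Hence $\fs=\fs'$, and so $x_i=x_{i'}$. By Proposition \ref{localization}(2), $\chi_i=\chi_{i'}$. By Theorem \ref{LLC}, $i=i'$.
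\end{proof}

\begin{lemma}\label{generation}
Every simple perverse sheaf in $D$ is one of the $\IC_\tau$.
\end{lemma}

\begin{proof}
Let $E$ be the category of Corollary \ref{HC intro}, and let $E'\subset E$ be the full subcategory of sums of the $\IC_\tau$, for all $i$. The modules $U(\fg^\vee)\otimes_{U(\fk_i^\vee)}\tau$ are projective generators of the category of $(\fg^\vee,K_i^\vee)$-modules. So by Corollary \ref{block} and Lemma \ref{orthogonal}, the category of $E'$-modules is the product of these categories.

Morphism spaces in $E$ are finitely generated over $\bC[\ft]^W$, so every simple $E$-module has a central character $c\in\ft/W$. Let $n(c)$ be the total number of irreducible $(\fg^\vee,K_i^\vee)$-modules, over all $i$, with infinitesimal character $c$. It is finite, and $n(c)=n(-c)$ by taking contragredients. Exactly $n(c)$ simple $E$-modules with central character $c$ are nonzero on $E'$.

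We claim that there are at most $n(c)$ simple $E$-modules with central character $c$ altogether. Let $N$ be one. Choose an orbit $\cX_x$ that is minimal among those for which $N$ is nonzero on
\[\cB_x=\bigoplus_\chi\IC(\cX_x,\chi).\]
Then $N$ is determined by the simple $\End_E(\cB_x)$-module $N(\cB_x)$. By Lemma \ref{parity}(2), the action factors through the endomorphism algebra of $\cB_x|_{\cX_x}$. At $\hbar=1$ this algebra is
\[\bC[\on{Lie}Z_x]^{Z_x^\circ}\rtimes\pi_0(Z_x).\]
Its simple modules correspond to the $Z_x$-conjugacy classes of pairs $(\nu,\chi)$. Here $\nu\in\on{Lie}Z_x$ is semisimple, and $\chi$ is a character of the component group of its centralizer; we use that the centralizer of $\nu$ in $Z_x^\circ$ is connected. By \eqref{support}, the central character is $\nu-\lambda/2$. So $N\mapsto(\lambda,y,-\nu,\chi)$ is an injection into the Langlands parameters with infinitesimal character $-c$. The claim follows from Theorem \ref{LLC}.

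Thus no simple $E$-module vanishes on $E'$. It follows that every simple perverse sheaf $\cA$ is a retract, in $E$, of an object of $E'$. So $\cA$ defines a finitely generated projective $E'$-module.

A finitely generated $(\fg^\vee,K_i^\vee)$-module has a finite resolution by modules $U(\fg^\vee)\otimes_{U(\fk_i^\vee)}\tau$ with $\tau$ finite-dimensional. To see this, choose a good filtration and lift a finite equivariant free resolution over $\Sym\fp_i^\vee$. For a projective module the resolution splits. Hence there is an isomorphism in $E$
\[\cA\oplus\cB\is\cB'\qquad\text{with }\cB,\cB'\in E'.\]

For any $x$, take the $Z_x^\circ\times\Gm$-equivariant cohomology of the stalk at $x$, and specialize at $\nu=0$, $\hbar=1$. This is an additive functor from $E$ to representations of $\pi_0(Z_x)$. By parity, its value on a perverse sheaf is isomorphic to the total cohomology of the stalk. So $\cA\oplus\cB$ and $\cB'$ have isomorphic total stalks everywhere. The total stalks of the simple perverse sheaves are linearly independent, by triangularity with respect to supports. Therefore $\cA$ is a summand of $\cB'$ as a perverse sheaf.
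\end{proof}

This also proves Corollary \ref{HC intro}, since $E=E'$.

\begin{thm}\label{main}
There are equivalences of dg-categories
\[D\is\Perf(T^*X^\vee[2]/G^\vee),\qquad D_\hbar\is\Perf^{G^\vee}(\sD_\hbar(X^\vee))\is\bigoplus_{i\in\cI}\Perf(U_\hbar,K_i^\vee),\]
compatible with the actions of the derived Satake category. The second takes the simple perverse sheaves to the modules $P_\tau$.
\end{thm}

\begin{proof}
The Satake category and $D_\hbar$ are generated by their pure complexes of weight zero. These form a monoidal dg-category and a module dg-category over it. Their Hom complexes carry mixed Hodge structures, compatible with composition and convolution \cite{Tu}. By \cite{BF} and Lemma \ref{parity}, the $n$-th cohomology of each Hom complex is pure of weight $n$.

We now use the usual argument that purity implies formality, as in \cite[\S6]{BF} and \cite{CY1}. Deligne's splitting gives each Hom complex a second grading, in which $H^n$ has degree $n$. Truncating along the diagonal gives a chain of quasi-isomorphisms from the complex to its cohomology. This chain is compatible with tensor products of complexes \cite{CH}. So it applies simultaneously to the monoidal category and to the module category, and identifies both with their graded cohomology categories. For the Satake category, this formality together with the additive equivalence of Section \ref{Hecke} is the derived Satake equivalence.

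By Corollary \ref{block} and Lemmas \ref{orthogonal} and \ref{generation}, the graded cohomology category on $\cX$ is the category of sums of shifts of the $P_\tau$, for all $i\in\cI$, with its natural action of the bimodules $U_\hbar\otimes V$. The $P_\tau$ generate the perfect complexes, and their Hom complexes have zero differential. Taking the idempotent-complete pretriangulated hulls gives the second equivalence.

The same argument applies to $D$. By Lemma \ref{parity}(1), its graded cohomology category is the quotient of the previous one by $\hbar$, and $\sD_\hbar(X^\vee)/\hbar=\bC[T^*X^\vee[2]]$. This gives the first equivalence.
\end{proof}

\end{document}
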